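\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{tm}{Theorem}
\newtheorem{co}[tm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\del}{\partial}

\begin{document}

\title[Lens space surgeries and two conjectures]{Lens space surgeries and the conjectures of\\ Goda--Teragaito and Saito}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K10; Secondary 57K33, 57K43}
\keywords{Lens space surgery, Seifert genus, open book, symplectic filling}

\begin{abstract}
Using symplectic fillings, we show that a knot in $S^3$ with a lens space surgery and the Alexander polynomial of a torus knot is a torus knot. We deduce that a lens space surgery on a hyperbolic knot of genus $g$ has slope at most $3g+3$, apart from $19$--surgery on the $(-2,3,7)$ pretzel knot. This bound is attained infinitely often and was conjectured by Saito. We also settle the last open case of the conjecture of Goda and Teragaito.
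\end{abstract}

\maketitle

\section{Introduction}

Write $K_r$ for the result of Dehn surgery with slope $r$ on a knot $K\subset S^3$, and $g$ for the genus of $K$. Suppose that $K_r$ is a lens space. Goda and Teragaito \cite{GT} conjectured that if $K$ is hyperbolic, then it is fibered and
\begin{equation}\label{Eq:GT}
2g+8\le |r|\le 4g-1 .
\end{equation}
Rasmussen \cite{Ras} proved that $|r|\le 4g+3$ for every nontrivial knot, and Baker \cite{Baker} then established the upper bound in \eqref{Eq:GT}. Saito \cite{Saito} conjectured that the true upper bound for hyperbolic knots is $3g+3$, with one exception. The best result so far is due to Baker, Kegel and McCoy \cite[Corollary 1.13]{BKM}: unless $K$ is a $(2,b)$ torus knot, $|r|\le 3g+4$. Here we prove the optimal bound.

\begin{tm}\label{T:Bound}
Suppose that $K$ is nontrivial and $K_r$ is a lens space. Then
\[
|r|\le 3g+3,
\]
unless, up to mirror image, $K$ is a torus knot $T(2,b)$ or $T(3,b)$, or $K$ is the $(-2,3,7)$ pretzel knot and $r=19$.
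\end{tm}

\noindent For every $j\ge2$ there is a hyperbolic knot of genus $3j-1$ with a lens space surgery of slope $9j$ \cite{Saito}, so equality holds infinitely often. Saito's conjecture also contains a lower bound, which was proved by Greene \cite{GrLens}. Theorem~\ref{T:Bound} therefore completes its proof.

The slope $3g+4$ is realized by every $T(3,b)$. The difficulty is to show that no hyperbolic knot imitates one of these, since an imitation would have the same knot Floer homology and the same lens space surgery. The same difficulty arises at the other end of \eqref{Eq:GT}. There Greene \cite{GrLens,GrCable} proved the lower bound except for imitations of $T(3,5)$ and $T(4,5)$. The first were recently excluded by Guo \cite{Guo} and by Schmalian and Sivek \cite{SS}, and the second remained open. We exclude imitations of all torus knots.

\begin{tm}\label{T:Torus}
If $K$ admits a lens space surgery and has the Alexander polynomial of a nontrivial torus knot $T$, then $K$ is $T$ or its mirror image.
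\end{tm}

\begin{co}\label{C:GT}
The conjecture of Goda and Teragaito is true.
\end{co}

Theorem~\ref{T:Torus} was known for $T(2,b)$, by work of Baker, Rasmussen, Tange and Ni (see \cite{NiEx}), and for knots of genus at most five \cite{SS}. In general, Greene \cite{GrLens} showed that every integral lens space surgery is matched by a surgery on a Berge knot $B$ with the same knot Floer homology. Theorem~\ref{T:Torus} proves the Berge conjecture whenever $B$ is a torus knot. In particular, the pairs $(r,g)$ realized by non-torus knots are exactly those realized by non-torus Berge knots. We do not prove the Berge conjecture in the other cases. For example, we do not exclude hyperbolic imitations of cable knots, and we do not classify the knots with $|r|=3g+3$.

The proof starts from a theorem of Hedden and Plamenevskaya \cite{HP}, who showed that the dual knot of a lens space surgery supports a tight contact structure for both orientations, and suggested that this might bear on the Berge conjecture. We fill one of these structures, attach a handle, and look for exceptional spheres. This is a symplectic counterpart of Greene's lattice embedding argument. It is close in spirit to the use of caps in \cite{ElRem,GS,EG}. As in \cite{NiEx,SS}, the final contradiction comes from the degeneracy slope of the monodromy.

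Section~\ref{Sec:Proof} collects known results and reduces the theorems to three statements. The main one is proved in Section~\ref{Sec:Filling}. The other two are arithmetic, and are proved in Section~\ref{Sec:Arith}. All manifolds are oriented, $-Y$ is $Y$ with the opposite orientation, and $T(a,b)$ is the positive torus knot, with $2\le a<b$.

\section{Outline of proof}\label{Sec:Proof}

Torus knots are easy to handle, since the lens space slopes of $T(a,b)$ are the numbers $ab+1/m$ \cite{Moser}. For any other nontrivial knot the slope is an integer \cite{CGLS}, and after passing to the mirror image we may take it to be a positive integer $p$. The only satellite examples are the $(2,2a'b'\pm1)$--cables of the knots $T(a',b')$, with $p=4a'b'\pm1$ \cite{BL,Wu}.

\subsection{The slope}
If $K_p$ is a lens space, then $K$ is fibered \cite{OS,Gh,NiFib}. Greene's inequality \cite[Theorem 1.4]{GrLens} can be written as
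\begin{equation}\label{Eq:Greene}
p-2g\ \ge\ \tfrac15\bigl(3+2\sqrt{40g+1}\bigr)\qquad\text{unless }(p,g)=(5,1).
\end{equation}
This is the lower bound in Saito's conjecture. It implies that $p\ge 2g+3$. Together with Reidemeister torsion it gives the following lemma, which is proved in Section~\ref{Sec:Arith}.

\begin{lem}\label{L:Class}
Suppose that $K_p$ is a lens space and that $K$ has the Alexander polynomial of $T=T(a,b)$. Then $p=ab+\ep$ with $\ep=\pm1$, and there is an orientation preserving diffeomorphism $K_p\to T_p$ taking the homology class of the meridian of $K$ to that of $T$.
\end{lem}

\subsection{The monodromy}
Let $F$ be the fiber of $K$, let $\varphi$ be the monodromy, and let $\tau$ be the right-handed Dehn twist along $\del F$. We write $c(\varphi)$ for the fractional Dehn twist coefficient. The following facts are known.

\begin{prop}\label{P:Mono}
Suppose that $K$ is hyperbolic and $K_p$ is a lens space.
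\begin{enumerate}
\item The open book $(F,\varphi)$ supports the tight contact structure on $S^3$.
\item Let $d$ be the number of boundary prongs of the pseudo-Anosov representative of $\varphi$. Then $c(\varphi)=1/d$, $\ 2\le d\le 4g-2$, and $|p-d|\le1$.
\item The pseudo-Anosov representative has no fixed points.
\end{enumerate}
\end{prop}

\noindent Part (1) is in \cite{Hedden}. Part (2) follows from \cite[Theorem 5.3]{GO} and \cite[Theorem 8.8]{Gabai}, because lens spaces contain no essential laminations; see \cite[Section 3]{SS}. Part (3) is Ni's theorem \cite{NiFix}.

We also use a result of Honda, Kazez and Mati\'c \cite[Theorem 1.1 and Proposition 3.1]{HKM}: if $\psi$ is freely isotopic to a pseudo-Anosov map and $(F,\psi)$ supports a tight contact structure, then $c(\psi)>0$.

\subsection{A tight open book}
The monodromy of $T(a,b)$ satisfies $\varphi^{ab}=\tau$. Our main step shows that an imitation would inherit a weak form of this identity. Its proof occupies Section~\ref{Sec:Filling}.

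\begin{prop}\label{P:Tight}
Suppose that $K$ is hyperbolic, has the Alexander polynomial of $T(a,b)$, and has a lens space surgery of slope $p=ab+\ep$, where $\ep=\pm1$. Then the open book with page $F$ and monodromy $(\varphi^{ab}\tau^{-1})^{\ep}$ supports a tight contact structure.
\end{prop}

\subsection{Large slopes}
The last ingredient is an analysis of Greene's changemaker lattices, given in Section~\ref{Sec:Arith}. It describes the case of equality in the bound of \cite{BKM}.

\begin{prop}\label{P:Lattice}
Suppose that $K_p$ is a lens space and $3g+4\le p<4g$. Then either $(p,g)=(19,5)$, or $K$ has the Alexander polynomial of some $T(3,b)$.
\end{prop}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{T:Torus}]
Let $T=T(a,b)$. The Alexander polynomial distinguishes torus knots up to mirror image, so it is enough to show that $K$ is neither a satellite nor hyperbolic.

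Let $m=2a'b'\pm1$. The Alexander polynomial of the $(2,m)$--cable of $T(a',b')$ has roots of orders $2a'b'$ and $2m$, and the order of each root divides one of these numbers. Neither number divides the other. On the other hand $\Delta_T$ has a root of order $ab$, and the orders of all its roots divide $ab$. So $K$ is not a satellite.

Suppose that $K$ is hyperbolic. By Lemma~\ref{L:Class}, $p=ab+\ep$. The map $\psi=(\varphi^{ab}\tau^{-1})^\ep$ is freely isotopic to a pseudo-Anosov map, so Proposition~\ref{P:Tight} gives
\[
0<c(\psi)=\ep\Bigl(\frac{ab}{d}-1\Bigr).
\]
Hence $\ep(ab-d)\ge1$, and $\ep(p-d)\ge2$. This contradicts Proposition~\ref{P:Mono}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Bound}]
For $T(a,b)$ we have $|r|\le ab+1$ and
\[
2(ab+1)-2(3g+3)=2-(a-3)(b-3),
\]
which is positive only if $a\le3$. For the $(2,2a'b'+\ep)$--cable of $T(a',b')$ we have $p=4a'b'+\ep$ and
\[
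3g+3-p=3(a'-1)(b'-1)-a'b'+\tfrac12(\ep+3)>0 .
\]
Finally, suppose that $K$ is hyperbolic and $p\ge3g+4$. Proposition~\ref{P:Mono} gives $p\le 4g-1$, so $(p,g)=(19,5)$ by Proposition~\ref{P:Lattice} and Theorem~\ref{T:Torus}. The $(-2,3,7)$ pretzel knot is the only hyperbolic knot of genus five with a positive lens space surgery \cite[Theorem 1.2]{SS}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:GT}]
Fiberedness and the upper bound were recalled above. Greene showed that a hyperbolic knot with $p<2g+8$ must have $(p,g)=(14,4)$ and the knot Floer homology of $T(3,5)$, or $(p,g)=(19,6)$ and the knot Floer homology of $T(4,5)$. (See \cite[Theorem 1.4]{GrLens}, \cite[Section 5.2]{GrCable}, and the summary in \cite[Section 1]{SS}.) Theorem~\ref{T:Torus} excludes both cases.
\end{proof}

\section{A symplectic filling}\label{Sec:Filling}

In this section we prove Proposition~\ref{P:Tight}, and we keep its hypotheses throughout. Put $T=T(a,b)$, so that $2g=ab-a-b+1$. We first build a symplectic manifold $V$ in which $K$ bounds a disk, and compare it with an algebraic model for $T$. We then blow down an exceptional sphere, remove the disk, and take a cyclic cover. Theorem~\ref{T:Bound} needs only the case $\ep=1$, which is the simpler one.

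\subsection{Toric coordinates}\label{SS:Toric}
Collapse $\del F$ to a point. The pseudo-Anosov map acts on the resulting closed surface, and this point is its only fixed point. Nearby, the map is a rotation through $2\pi/d$ composed with the flow of a $\Z/d$--invariant Hamiltonian which vanishes on the stable and unstable prongs. Cut off this Hamiltonian near the fixed point, and smooth the other singularities in the same way (see \cite[Section 3.2]{CC}). The flow preserves each sector between adjacent prongs, and the rotation moves the sector off itself. We therefore obtain an area preserving diffeomorphism which has exactly one fixed point and is a rotation near it.

Let $\theta\colon N\to\R/\Z$ be its mapping torus, $\omega_N$ the closed two-form induced by the area form, and $\gamma$ the orbit of the fixed point. Then $M=N\setminus\gamma$ is the complement of $K$. A solid torus around $\gamma$ has coordinates $(\rho,x,\theta)$, with $\rho\in[\rho_0,R]$, $x\in\R/\Z$ and $\gamma=\{\rho=R\}$, in which
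\[
\omega_N=d\rho\wedge dx+\vartheta\, d\rho\wedge d\theta
\]
for a constant $\vartheta$. We choose them so that $\del_x$ is the longitude of $K$, $\del_\theta$ is its meridian, and $R$ is the area of a fiber. Let $M_0$ be the complement of the open solid torus.

Give $\R\times N$ the symplectic form $\Omega=\omega_N+dt\wedge d\theta$. Put $s=t+H$, where $H$ is a function on $N$ equal to $\vartheta\rho$ on the solid torus. On $\R\times M$ we can write
\[
\Omega=d\lambda,\qquad \lambda=\alpha+s\,d\theta,
\]
where $\alpha$ is a one-form on $M$ equal to $\rho\,dx$ outside $M_0$. (The obstruction to finding $\alpha$ lies in $H^2(M_0,\del M_0;\R)\cong\R$, and it vanishes by the choice of $R$.)

Over the strip $\rho_0\le\rho\le R$, the pair $(\rho,s)$ is the moment map for the torus action in $(x,\theta)$. We describe domains by their images in this strip. Over an \emph{edge} with primitive normal $(i,j)$, the orbits of $i\del_x+j\del_\theta$ are collapsed, as in symplectic cutting \cite{Lerman}.

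Let $r$ be a positive integer and let $C$ be large. Choose a path in the strip which starts horizontally at $(\rho_0,\pm C)$, along which $\rho$ increases and $s/\rho$ is strictly monotone, and which ends on an edge in the line $\rho+rs=0$. Let $Y_\pm(r)$ be the union of the tori over this path with the copy of $M_0$ at height $s=\pm C$. Then $\lambda$ is a contact form on $Y_\pm(r)=\pm K_r$. The contact structure $\xi_\pm(r)$ which it defines is supported, in the sense of \cite{BEV}, by the rational open book whose pages are the level sets of $\theta$ and whose binding is the dual knot. If instead we start at $(\rho_0,C)$ and end on the line $s=0$, we get a hypersurface $Y(\infty)=S^3$, carrying the standard contact structure with binding $K$.

Since $K_p$ is a lens space, both $\xi_+(p)$ and $\xi_-(p)$ are tight \cite[Section 1]{HP}. We will use $\xi_\ep(p)$.

\subsection{The algebraic model}\label{SS:Model}
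If $\ep=1$, take the minimal smooth toric blow-up of $\C^2$ whose fan contains the ray through $(b,a)$. If $\ep=-1$, take the minimal smooth toric compactification of $\C^2$ whose fan contains the ray through $-(b,a)$. In either case the curves which are added form a chain. It consists of a $(-1)$--curve corresponding to the given ray, with Hirzebruch--Jung strings $Q_a$ and $Q_b$ of determinants $a$ and $b$ on its two sides.

The curve $z^a=w^b$ meets the chain once, transversely, at a point of the $(-1)$--curve. Blow up this point, and call the exceptional curve $e_T$. Let $v_1,\dots,v_n$ be the proper transform of the chain, and let $v_*$ be the curve between $Q_a$ and $Q_b$. Now $v_*^2=-2$, and every $v_i^2\le-2$.

Let $V_T$ be the part of this surface lying over the unit ball if $\ep=1$, and the part lying outside the unit ball if $\ep=-1$. The curve $z^a=w^b$ gives a disk in $V_T$ with boundary $T$. Its class $\delta_T\in H_2(V_T,\del V_T)=H_2(V_T)$ has square $-\ep p$. Removing a neighborhood of the disk leaves the linear plumbing $P$ of the $v_i$, so $\del P=\ep T_p$. The curve $e_T$ meets $v_*$ and the disk once each. Thus the meridian of $T$ is, up to sign, the boundary of a normal disk to $v_*$ in $P$.

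We identify $\ep K_p$ with $\del P$ by Lemma~\ref{L:Class}, and write $\Lambda=H_2(P)$. This lattice is negative definite, and it has no vectors of square $-1$.

\subsection{The manifold $V$}
We use the classification of tight contact structures on lens spaces \cite{Giroux,Honda}. Each one on $\del P$ is isotopic to the boundary of a Stein structure on $P$ with
\begin{equation}\label{Eq:Rot}
|c_1(v_i)|\le -v_i^2-2,
\end{equation}
and two of them which induce the same $\mathrm{Spin}^c$ structure are isotopic. So $P$ is a strong filling of $\xi_\ep(p)$. After rescaling it and adding a piece of the symplectization, we may glue it along $Y_\ep(p)$.

Let $S$ be a hypersurface $Y(\infty)$ defined by a concave path, translated vertically so that it ends on a line $s=s_0<0$. It has contact type for the form $\alpha+(s-s_0)\,d\theta$.

\emph{The case $\ep=1$.} Take $s_0$ slightly below the end of $Y_+(p)$, and take $S$ above and to the right of $Y_+(p)$. Let $V$ be the union of $P$ with the region between $Y_+(p)$ and $S$, with edges on the lines $\rho+ps=0$ and $s=s_0$. This is a strong filling of $S^3$, so it is a blow-up of the four-ball \cite{Gromov,ElFill,McDuff}. We also write $\widetilde V=V$.

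\emph{The case $\ep=-1$.} Take $s_0\ll0$. Consider the region below $Y_-(p)$ and above $S$, with edges on the lines $\rho+ps=0$, $\rho=R$ and $s=s_0$. Resolve the corner at $(R,-R/p)$ by inserting short edges with normals $(1,j)$, $0<j<p$. Let $\widetilde V$ be the union of this region with $P$. For $0\le j<p$, let $E_j$ be the sphere over the edge with normal $(1,j)$. Then $E_0$ has square $-1$ and runs along $\R\times\gamma$, while the other $E_j$ have square $-2$. Let $V$ be the result of blowing down $E_0,\dots,E_{p-1}$ in turn.

In this case $S$ is a concave boundary, and filling it with a ball gives a closed symplectic manifold $Z=\widetilde V\cup B^4$. This manifold contains a \emph{neck} $[t_0,t_1]\times N$, where $t_1$ and $t_0-s_0$ do not depend on $s_0$. Let $f\in H_2(Z)$ be the class of a fiber of $N$.

\smallskip
In both cases, the edge on $s=s_0$ is a symplectic disk $D$ with boundary $K$. Topologically, $V$ is obtained from $P$ by attaching a two-handle along the dual knot, and $D$ is its cocore. So $V$ is simply connected, and the class $\delta\in H_2(V)$ of $D$ satisfies $\delta^2=-\ep p$ and $\delta^\perp=\Lambda$. When $\ep=-1$ we regard $H_2(V)$ as a summand of $H_2(Z)=H_2(V)\oplus\Z^p$. Then $\delta$ is the sum of $f$ and the $p$ exceptional classes which span $\Z^p$.

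\begin{lem}\label{L:Chern}
We have $c_1(\delta)=-\ep(a+b)$. The square of $c_1(V)$ is $-n-1$ if $\ep=1$, and $9-n$ if $\ep=-1$. The same formulas hold for $V_T$ and $\delta_T$.
\end{lem}

\begin{proof}
Let $\ep=1$. The binding $K$ has self-linking number $2g-1$, so the adjunction formula for $D$ gives $c_1(\delta)=1+\delta^2+(2g-1)=-(a+b)$. Since $V$ is a ball blown up $n+1$ times, $c_1^2=-n-1$.

Let $\ep=-1$. Then $c_1(\delta)=c_1(f)+p=2-2g+p=a+b$. The closed manifold $V\cup B^4$ has $b^+=1$ and $b^-=n$, so $c_1^2=2\chi+3\sigma=9-n$.

The same computations apply to the model. There, when $\ep=-1$, the class $\delta_T$ is represented by the smooth genus $g$ curve $z^a-w^b=1$.
\end{proof}

\begin{lem}\label{L:Lattice}
We may choose the filling $P$ so that the $v_i$ are symplectic spheres meeting orthogonally, and so that there is a class $e\in H_2(V)$ with
\[
e^2=-1,\qquad c_1(e)=1,\qquad e\cdot\delta=e\cdot v_*=1,\qquad e\cdot v_i=0\ \ (v_i\ne v_*).
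\]
\end{lem}

\begin{proof}
Start with a Stein structure on $P$ as above. The dual knot is homologous to the meridian of $K$, up to sign. By Lemma~\ref{L:Class}, it is therefore homologous to the boundary of a normal disk to $v_*$, up to sign. Capping off the core of the two-handle accordingly gives a class $e$ with $e\cdot\delta=1$, $e\cdot v_*=\pm1$, and $e\cdot v_i=0$ for the other $v_i$. Reverse the orientations of all the $v_i$, if necessary, so that $e\cdot v_*=1$. Then
\[
e=v_*^\vee+\delta/\delta^2,
\]
where $v_*^\vee\in\Lambda\otimes\mathbf{Q}$ is the dual basis vector. The same formula holds for $e_T$, so $e^2=e_T^2=-1$.

By Lemma~\ref{L:Chern}, the restrictions of $c_1(V)$ and $c_1(V_T)$ to $\Lambda$ have the same square. The second takes the value $2+v_i^2$ on each $v_i$, which is extremal in \eqref{Eq:Rot}. All entries of the inverse of the intersection matrix of $P$ are negative. Hence the square of a class satisfying \eqref{Eq:Rot} is minimized only by $\pm c_1(V_T)|_\Lambda$, and so $c_1(V)|_\Lambda=\pm c_1(V_T)|_\Lambda$.

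In the model $c_1(e_T)=1$, so $c_1(V_T)$ takes the value $1-(a+b)/p$ on $v_*^\vee$. If the sign above is $-$, then $c_1(e)=-1+2(a+b)/p$. This number is odd, since $e^2=-1$, so $p$ divides $a+b$. That forces $p=5$ and $T=T(2,3)$, in which case every $v_i^2=-2$ and the two signs agree. Thus we may take the sign to be $+$, and $c_1(e)=1$.

It follows that $\xi_\ep(p)$ has the same $\mathrm{Spin}^c$ structure as the canonical contact structure on $\del P$, viewed as the link of a cyclic quotient singularity. So the two are isotopic. We may therefore replace the Stein structure by a convex neighborhood of the symplectic chain $v_1,\dots,v_n$ \cite{GaySt,PS}. This changes neither the lattice nor $c_1$.
\end{proof}

\subsection{An exceptional sphere}
Choose a compatible almost complex structure $J$ for which the $v_i$ are holomorphic, as follows.

If $\ep=1$, we work in $V$. We require that $D$ be holomorphic and that $J$ be cylindrical near $\del V$.

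If $\ep=-1$, we work in $Z$, and we require that the $E_j$ be holomorphic. On the neck we use a fixed $t$--invariant structure which makes the fibers of $N$ holomorphic and takes $\del_t$ to the vector field generating the suspension flow. The only closed irreducible curves in the neck are then the fibers.

Elsewhere we take $J$ to be generic. Thus every closed simple curve, other than the $v_i$, the $E_j$ and the fibers in the neck, has nonnegative index.

\begin{lem}\label{L:Sphere}
The class $e$ is represented by an embedded $J$--holomorphic sphere $\Sigma$.
\end{lem}

\begin{proof}
First, $\delta\cdot A\ge0$ for every closed $J$--curve $A$. If $\ep=1$ this holds because $D$ is holomorphic. If $\ep=-1$, then $\delta$ is the sum of $f$ and a positive combination of the $E_j$, while $\delta\cdot f=p$ and $\delta\cdot E_j=0$.

Next, $e$ is a positive combination of $J$--curves. If $\ep=1$, then $V$ is a blow-up of the ball, and a class with square $-1$ and $c_1=1$ is the class of one of the exceptional spheres. Such a class has a stable representative for every $J$ of the above type \cite{McDuff}. If $\ep=-1$, then $b^+(Z)=1$, $b_1(Z)=0$ and $e^2+c_1(e)=0$. By the wall crossing formula \cite{LL} and Taubes' theorem \cite{Taubes}, either $e$ or $-c_1-e$ has a $J$--holomorphic representative. The second does not, since its product with $\delta$ is $-(a+b)-1$.

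Since $e^2<0$, some component $A$ has $e\cdot A<0$, and hence $A^2<0$. The class $e$ is nonnegative on the $v_i$, the $E_j$ and $f$, so $A$ is none of these curves, and its index is nonnegative. The adjunction formula now shows that $A$ is an embedded sphere with $A^2=-1$.

We have $0\le\delta\cdot A\le\delta\cdot e=1$. The complement $\delta^\perp$ is the negative definite lattice $\Lambda$ or $\Lambda\oplus\Z^p$. If $\delta\cdot A=0$, then $A$ lies in $\Z^p$, because $\Lambda$ has no vectors of square $-1$. This would give $e\cdot A=0$. So $\delta\cdot A=1$, and $A-e\in\delta^\perp$. As $(A-e)^2=-2-2e\cdot A\ge0$, we conclude that $A$ represents $e$.
\end{proof}

When $\ep=-1$, the sphere $\Sigma$ may enter the ball. This is where we use the absence of fixed points.

\begin{prop}\label{P:Confine}
If $\ep=1$, or if $\ep=-1$ and $s_0\ll0$, then the class $e$ is represented by an embedded symplectic sphere in the interior of $\widetilde V$. This sphere is disjoint from $Q_a$, $Q_b$ and the $E_j$, and it meets $D$ once, transversely and positively.
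\end{prop}

\begin{proof}
If $\ep=1$, then $\Sigma$ has these properties by positivity of intersections. Let $\ep=-1$. Positivity still shows that $\Sigma$ misses $Q_a$, $Q_b$ and the $E_j$. Since $e\cdot f=1$, it meets each fiber in the neck once, transversely. So in the neck it is a section over the cylinder $[t_0,t_1]\times\R/\Z$. This section solves Floer's equation, and its energy is the integral of $\omega_N$.

Lengthening the neck by $\ell$ adds $\ell\cdot PD(f)$ to the class of the symplectic form. Hence the area of $\Sigma$ is $t_1-t_0$ plus a constant independent of $s_0$. The area of $\Sigma$ inside the neck is $t_1-t_0$ plus the energy, so the energy is bounded independently of $s_0$. For $s_0\ll0$ there is therefore a subcylinder of length three on which the energy is as small as we like. By compactness for Floer's equation, the section over the middle third is $C^1$--close to the cylinder over a closed flow line of period one. The only such flow line is $\gamma$.

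Use the coordinates $(\rho,x)$ to identify the cross sections of the solid torus around $\gamma$ with a disk in $\C$. Over some cylinder $[t_*,t_*+1]\times\R/\Z$, the sphere $\Sigma$ is then the graph of a $C^1$--small complex function $u$. This function does not vanish, because $\Sigma$ misses $E_0$.

We claim that $u$ has winding number zero. Let $X$ be the part of $Z$ below the level $t_*$. It is the trace of $0$--surgery on $K$, so $H_2(X)$ is generated by $f$. Both $\Sigma'=\Sigma\cap X$ and $E'=E_0\cap X$ are embedded symplectic disks. Their boundaries are isotopic in the solid torus, so $[\Sigma']=[E']+jf$ for some $j$. Frame both boundaries using the product structure of the solid torus. Then $E'$ has self-intersection $0$ and relative Chern number $1$. So $\Sigma'$ has self-intersection $2j$ and relative Chern number $1+j(2-2g)$. The adjunction formula gives $1+j(2-2g)=1+2j$, whence $j=0$. The intersection number of $\Sigma'$ with $E'$ is now the winding number of $u$, up to sign. The disks are disjoint, which proves the claim.

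Now modify $u$, leaving it unchanged near $t_*+1$. As $t$ decreases, first scale it down by a very small factor, and then deform it to a constant through nonvanishing functions of that small size. The new graph is $C^1$--close to $\R\times\gamma$, so it is symplectic. Below $t_*$, replace $\Sigma'$ by the surface on which $\rho$ and $x$ are constant, continued down to the edge $s=s_0$. This is a symplectic disk parallel to $E'$. It lies in $\widetilde V$ and meets $D$ once. Since $j=0$, the new sphere still represents $e$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:Tight}}
Blow down the sphere of Proposition~\ref{P:Confine}, and also the $E_j$ if $\ep=-1$. Each sphere meets the disk once, and we perturb this intersection to be orthogonal before blowing down. We get a simply connected symplectic manifold $V'$, equal to $\widetilde V$ near its boundary. It contains $Q_a$, $Q_b$, and a symplectic disk $D'$ which is disjoint from them and bounded by $K$.

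The group $H_2(V')=e^\perp\subset H_2(V)$ has a basis consisting of $v_*+e$ and the spheres in $Q_a\cup Q_b$. The class $\delta'=\delta+e$ of $D'$ has square $-\ep p+1=-\ep ab$. It pairs to $1$ with $v_*+e$, and to $0$ with the rest of the basis. So its coefficient on $v_*+e$ is $\delta'^2$, and
\begin{equation}\label{Eq:Relation}
\delta'=-\ep ab\,(v_*+e)+\sum_{v_i\ne v_*}k_iv_i\qquad(k_i\in\Z).
\end{equation}

\emph{Removing the disk.} Translate $s$ so that $s_0=0$. By the symplectic neighborhood theorem, the toric coordinates near $\del D'$ extend over a neighborhood of $D'$. For some constant $\rho'$ and some small $\eta$, this neighborhood is the toric domain
\[
0\le s\le 2\eta,\qquad \ep(\rho-\rho'+ab\,s)\ge0,
\]
cut off by $S$. The direction of the second edge is determined by $\delta'^2=-\ep ab$. Let $W$ be the result of deleting the part with $s<\eta$ and rounding the corner.

Then $\del W=\ep K_{ab}$. It is the union of a copy of $M_0$ with the tori over a path. This path follows $S$ down to height $\eta$, and then runs horizontally to the edge with normal $(1,ab)$. Let $\nu$ be its outward normal. If $\ep=1$, then $\nu$ turns clockwise from $(0,1)$ to $(0,-1)$. If $\ep=-1$, then the second coordinate of $\nu$ is always negative. In both cases $\nu=(0,-1)$ on the final horizontal segment.

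The contact structure $\xi_\ep(ab)$ is defined by a form $\beta$ equal to $\alpha+\ep C'd\theta$ on $M_0$ and to $h_1dx+h_2d\theta$ over the path. Here $C'$ is any large constant, and $(h_1,h_2)$ turns strictly monotonically through the right half plane, from $(\rho_0,\ep C')$ to the direction $(ab,-1)$. On $M_0$ we have $\beta\wedge\Omega=\beta\wedge d\beta>0$. Over the path, $\beta\wedge\Omega$ has the sign of $(h_1,h_2)\cdot\nu$.

We can make this product positive. If $\ep=1$, let $(h_1,h_2)$ turn with $\nu$ until it has almost reached its final direction. If $\ep=-1$, keep it close to the direction $(0,-1)$ until we reach the final segment. Thus $W$ is a weak filling of $\xi_\ep(ab)$.

\emph{The cyclic cover.} By \eqref{Eq:Relation}, the cycle $D'-\sum k_iv_i$ is null-homologous modulo $ab$ in $(V',\del V')$. Linking with it defines a homomorphism
\[
H_1\bigl(V'\setminus(D'\cup Q_a\cup Q_b)\bigr)\longrightarrow\Z/ab
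\]
which takes the meridian of $K$ to a generator. Remove small convex neighborhoods of $Q_a$ and $Q_b$ from $W$ \cite{GaySt,PS}, and take the corresponding cover of what remains.

One boundary component of this cover is the connected $ab$--fold cover $\widetilde Y$ of $\ep K_{ab}$. The others are concave. They cover links of cyclic quotient singularities, with their canonical contact structures, so they are again such links, and we can fill them. The result is a weak filling of $\widetilde Y$. Hence the lift of $\xi_\ep(ab)$ to $\widetilde Y$ is tight \cite{Gromov,ElFill}.

Finally, the preimage of $M_0$ in $\widetilde Y$ is the mapping torus of $\varphi^{ab}$. The surgery slope $\del_x+ab\,\del_\theta$ lifts to the slope $+1$, which meets each page once. So the rational open book lifts to an honest open book with page $F$. Surgery with slope $+1$ on a binding composes the monodromy with $\tau^{-1}$, and reversing the orientation inverts it. The monodromy is therefore $(\varphi^{ab}\tau^{-1})^\ep$. \qed

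\section{Invariants of lens spaces}\label{Sec:Arith}

It remains to prove Lemma~\ref{L:Class} and Proposition~\ref{P:Lattice}.

\subsection{Proof of Lemma~\ref{L:Class}}
Let $\mu\in H_1(K_p)$ be the meridian, and let $k\mu$ and $l\mu$ be the classes of the cores of the two Heegaard solid tori. We compute the Reidemeister torsion of $K_p$ from the surgery description and from the Heegaard splitting \cite{Turaev}. For every $p$th root of unity $\zeta\ne1$, this gives
\begin{equation}\label{Eq:Torsion}
|\Delta_K(\zeta)|\,|\zeta^k-1|\,|\zeta^l-1|=|\zeta-1|^2 .
\end{equation}
Since $k$ and $l$ are prime to $p$, the algebraic integer $\Delta_K(\zeta)$ has norm $\pm1$. If a prime $\ell$ divided both $p$ and $a$, then at an $\ell$th root of unity $\zeta\neq1$ we would have $|\Delta_T(\zeta)|=b\,|\zeta-1|/|\zeta^b-1|$, and the norm would be $\pm b^{\ell-1}$. The same applies to $b$, so $p$ is prime to $ab$.

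Equation \eqref{Eq:Torsion} now reads
\[
|\zeta^{ab}-1|\,|\zeta^k-1|\,|\zeta^l-1|=|\zeta-1|\,|\zeta^a-1|\,|\zeta^b-1| .
\]
By Franz's independence lemma (see \cite{TuraevIntro}), the multisets $\{\pm ab,\pm k,\pm l\}$ and $\{\pm1,\pm a,\pm b\}$ agree modulo $p$. So $p$ divides one of $ab\pm1$, $a\pm1$, $b\pm1$. By \eqref{Eq:Greene} we have $p\ge(a-1)(b-1)+3$, which gives $p>b+1$ and $2p>ab+1$. Hence $p=ab\pm1$ and $\{\pm k,\pm l\}=\{\pm a,\pm b\}$.

The same conclusion holds for $T_p$. A lens space with a chosen generator of $H_1$ is determined by the classes of its two cores, up to sign. So there is a diffeomorphism $K_p\to T_p$ which matches the meridians. The two meridians have the same self-linking number, $\pm1/p$, and $p>2$. So the diffeomorphism preserves orientation. \qed

\subsection{Changemaker lattices}
We recall some results of Greene \cite{GrLens,GrCable}. Suppose that $K_p$ is a lens space. Then $K_p$ bounds a negative definite linear plumbing, and the union of this plumbing with the orientation-reversed trace of the surgery has a diagonal intersection form. The generator of the homology of the trace becomes a vector $\sigma\in\Z^{n+1}$ with positive entries, at least one of which is $1$. This vector determines $\Delta_K$, and
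\[
p=\sum\sigma_i^2,\qquad 2g=\sum\sigma_i(\sigma_i-1).
\]
The lattice $L=\sigma^\perp$ is \emph{linear}. That is, it has a basis of \emph{vertices} $y_1,\dots,y_n$, each of norm at least $2$, such that $\langle y_i,y_{i+1}\rangle=-1$ and all other pairs are orthogonal. A nonzero vector is \emph{irreducible} if it is not a sum of two nonzero vectors with nonnegative product. Up to sign, every irreducible vector of $L$ is an \emph{interval}, that is, a sum of consecutive vertices \cite[Section 3]{GrLens}.

Let $m_k$ be the number of entries of $\sigma$ equal to $k$, and let $w$ be the number of distinct entries. For $y\in L$, let $\bar y_k$ be the sum of the coordinates of $y$ in the positions where $\sigma_i=k$. We call $\bar y=(\bar y_k)$ the \emph{type} of $y$. The types form the lattice
\[
\bar L=\Bigl\{\bar y\in\Z^w:\ \sum k\,\bar y_k=0\Bigr\},\qquad |\bar y|^2=\sum \bar y_k^2/m_k .
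\]
The map $L\to\bar L$ is the orthogonal projection along the span of the vectors of norm $2$.

An equality between the sums of two disjoint sets of entries of $\sigma$ gives a vector $y\in L$ with coordinates $0$ and $\pm1$. We call it a \emph{relation} if it contains no smaller such equality. Relations are irreducible. Indeed, if $y=y'+y''$, then $y_i'y_i''\le0$ for all $i$, so $\langle y',y''\rangle\ge0$ only if $y'$ and $y''$ have disjoint supports.

Recall also the \emph{Selling parameters} of a rank two lattice. If $z_1,z_2$ is a basis for which the three numbers
\[
-\langle z_1,z_2\rangle,\qquad \langle z_1,z_1+z_2\rangle,\qquad \langle z_2,z_1+z_2\rangle
\]
are nonnegative, then up to order these numbers depend only on the lattice \cite{CS}.

\begin{lem}\label{L:Linear}
\begin{enumerate}
\item Every relation $y$ has $\bar y_k\equiv0$ or $\pm1\pmod{m_k}$, for each entry $k$.
\item Up to sign, relations have at most $\binom w2$ nonzero types.
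\item If $w=3$, then one Selling parameter of $\bar L$ equals $1/m_k$ for some entry $k$, and the other two are greater than $1$.
\end{enumerate}
\end{lem}

\begin{proof}
The vectors of norm $2$ in $L$ are the differences of two coordinate vectors in positions where $\sigma$ has equal entries. They are irreducible, so up to sign they are also the intervals made of vertices of norm $2$. Comparing the two descriptions, we see that there are $w-1$ vertices of norm at least $3$. These cut the chain into $w$ runs of vertices of norm $2$, of lengths $m_k-1$ (possibly zero). The type of an interval depends only on which of these $w-1$ vertices it contains. This proves (2).

Fix $k$ with $m_k\geq2$, and order the positions where $\sigma_i=k$ so that the corresponding run consists of the successive differences of coordinate vectors, up to an overall sign. Then $\bar y_k\equiv0\pmod{m_k}$ for every vertex $y$, except for the neighbors of the run. On these the residue is $\pm1$, with opposite signs on the two sides. Summing over an interval gives (1).

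Let $w=3$. Let $y'$ and $y''$ be the two vertices of norms $n',n''\ge3$, and let the three runs have lengths $m'-1$, $m-1$, $m''-1$, in order. Projecting away from the runs gives
\[
\langle\bar y',\bar y''\rangle=-\frac1m,\qquad |\bar y'|^2=n'-2+\frac1{m'}+\frac1m,\qquad |\bar y''|^2=n''-2+\frac1{m''}+\frac1m .
\]
So the Selling parameters are $1/m$, $\ n'-2+1/m'$ and $n''-2+1/m''$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:Lattice}}
The hypothesis says that
\begin{equation}\label{Eq:Excess}
4\le p-3g=\tfrac12\sum\sigma_i(3-\sigma_i)=m_1+m_2-2m_4-5m_5-9m_6-\cdots .
\end{equation}
Let $k$ be the largest entry. If $k\le2$, then $p=4g+m_1$, contrary to hypothesis. So $k\ge3$.

Let $q$ be the smallest entry greater than $1$. If $m_1\ge q+2$, then the relation $q=1+\dots+1$ violates Lemma~\ref{L:Linear}(1). So $m_1\le q+1$. If $q\ge3$, it follows that $p-3g\le q+1-\frac12q(q-3)$, and then \eqref{Eq:Excess} forces
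\[
\sigma=(1,1,1,1,3,\dots,3).
\]

From now on let $q=2$, so $m_1\le3$. If $k\ge4$, write $k$ as a sum of twos and at most one $1$. If $k=3$, use the relation $1+3=2+2$. Lemma~\ref{L:Linear}(1) then gives
\[
m_2\le\max\bigl(3,\lfloor k/2\rfloor+1\bigr).
\]
For $k\ge5$ this implies $p-3g\le 4+\lfloor k/2\rfloor-\frac12k(k-3)\le1$. So $k$ is $3$ or $4$, and $m_2\le3$.

Suppose that $k=4$. Then \eqref{Eq:Excess} forces $m_1=m_2=3$ and $m_4=1$. If $m_3>0$, then $w=4$, and the relations
\begin{gather*}
2=1+1,\qquad 3=1+2,\qquad 3=1+1+1,\qquad 1+3=2+2,\\
4=1+3,\qquad 4=2+2,\qquad 4=1+1+2
\end{gather*}
have seven different types. This contradicts Lemma~\ref{L:Linear}(2). If $m_3=0$, then the basis $(-2,1,0)$, $(0,-2,1)$ of $\bar L$ gives the Selling parameters $\frac23$, $1$, $\frac53$. This contradicts Lemma~\ref{L:Linear}(3).

So $k=3$, $w=3$ and $m_1+m_2\ge4$. If $m_2=1$, then
\[
\sigma=(1,1,1,2,3,\dots,3).
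\]
Suppose that $m_2\ge2$. If $m_1=3$, then the first four relations listed above contradict Lemma~\ref{L:Linear}(2). For the three remaining pairs $(m_1,m_2)$, we use the basis $(-2,1,0)$, $(1,-2,1)$ of $\bar L$. It gives the following numbers.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{|c|ccc|}
\hline
(m_1,m_2)&\frac2{m_1}+\frac2{m_2}&\frac2{m_1}-\frac1{m_2}&\frac2{m_2}-\frac1{m_1}+\frac1{m_3}\\[2pt]
\hline
(2,3)&5/3&2/3&1/6+1/m_3\\
(1,3)&8/3&5/3&1/m_3-1/3\\
(2,2)&2&1/2&1/2+1/m_3\\
\hline
\end{array}
\]
The first row violates Lemma~\ref{L:Linear}(3). In the second row, the relation $3+3=2+2+2$ shows that $m_3\le3$. The last parameter is then $\frac23$, $\frac16$ or $0$, and none of these is $1$, $\frac13$ or $1/m_3$. In the third row two parameters must exceed $1$, so $m_3=1$. This gives $\sigma=(1,1,2,2,3)$ and $(p,g)=(19,5)$.

Only the two displayed families are left. For $(ab+1)$--surgery on $T(a,b)$, the vector $\sigma$ is the class $\delta_T$ of Section~\ref{SS:Model}. Its entries are the multiplicities in the embedded resolution of $z^a=w^b$, together with one more $1$. So the two families, with $j$ entries equal to $3$, are the vectors of $T(3,3j+1)$ and $T(3,3j+2)$. Since $\sigma$ determines the Alexander polynomial, the proposition follows. \qed

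\end{document}
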